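\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcoro}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bD}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
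\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{The Calabi--Yau equation on ALE symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Calabi--Yau equation on an ALE symplectic four-manifold for every volume form and every tame almost complex structure without rational curves, both being standard outside a compact set. In particular, the a priori estimates conjectured by Donaldson for closed manifolds hold for all compactly supported tame deformations of $\C^2$. No smallness, curvature or symmetry assumption is made.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\Om)$ be a symplectic four-manifold, let $J$ be an almost complex structure tamed by $\Om$ and let $\sigma$ be a positive volume form. The Calabi--Yau equation asks for a symplectic form $\om$, compatible with $J$, such that
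\begin{equation}\tag{CY}\label{CY}
\om^2=\sigma,\qquad [\om]=[\Om].
\end{equation}
For K\"ahler manifolds it was solved by Yau \cite{Yau} in the closed case. The asymptotically locally Euclidean (ALE) case is treated by Joyce in \cite[Chapter~8]{Joyce}.

Donaldson \cite{Don} conjectured that on a closed four-manifold the solutions of \eqref{CY} obey $C^\infty$ a priori bounds even if $J$ is not integrable. The difficulty is that $\om-\Om$ then has no potential, so that the zero order estimate on which Yau's argument rests is missing. Earlier work deals with this in one of the following ways.
\begin{itemize}
\item Weinkove \cite{Wei} obtained the bounds when the Nijenhuis tensor is small.
\item Tosatti, Weinkove and Yau \cite{TWY} obtained them under a positivity condition on the curvature. In general they reduced them to an exponential integral bound for a scalar function, which Guo and Phong \cite{GP} weakened to an $L^1$ bound.
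\item On the Kodaira--Thurston manifold and other torus bundles, the equation has been solved for data with continuous symmetries \cite{TW,FLSV,BFV}.
\end{itemize}

We prove the ALE version of the conjecture for structures without rational curves, together with the resulting existence theorem. As far as we know, this is the first setting where \eqref{CY} is solved with no smallness, curvature or symmetry hypothesis. The terminology is fixed in Section~\ref{prel}.

\begin{bigthm}\label{thmA}
Let $(M,\Om)$ be an ALE symplectic four-manifold. Let $J$ be a tame almost complex structure and $\sigma$ a positive volume form, both standard outside a compact set. Assume that $J$ has no rational curves. Then \eqref{CY} has a unique solution $\om$ such that $\nabla^k(\om-\Om)=O(r^{-3-k})$ for all $k\ge0$. It satisfies
\begin{equation}\label{bounds}
\om(v,Jv)\ge C^{-1}\Om(v,Jv),\qquad |\nabla^k(\om-\Om)|\le C_k\,r^{-3-k}.
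\end{equation}
The constants are uniform when $(J,\sigma)$ ranges over a $C^\infty$-compact family of such data, standard outside a fixed compact set.
\end{bigthm}

The hypothesis on rational curves is often automatic.

\begin{bigcoro}\label{corB}
If $\Om$ is exact, the conclusion of Theorem~\ref{thmA} holds for \emph{every} tame $J$ and every $\sigma$ which are standard outside a compact set. This applies to $\R^4$, to $T^*S^2$ and to the Milnor fibres of all simple singularities. If $(M,\Om)$ is only assumed to be minimal, the conclusion holds for an open dense set of $J$ and every $\sigma$.
\end{bigcoro}

On the projective plane, the method reduces Donaldson's conjecture to a bound near a single line.

\begin{bigthm}\label{thmC}
Let $J$ be an almost complex structure on $\CP^2$ tamed by the Fubini--Study form, let $\sigma$ be a positive volume form and let $V$ be an open neighborhood of a $J$-holomorphic line. Then the $C^k$ norm of a solution of \eqref{CY} is bounded in terms of $k,J,\sigma,V$ and $\sup_V|\om|$.
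\end{bigthm}

\begin{rem}
We do not settle the conjecture on closed manifolds. In the ALE case we do not treat structures with rational curves, nor data which are only asymptotic to the standard ones.
\end{rem}

\medskip
\noindent{\bf Strategy of the proof.}
Everything depends on a bound for the trace $u$ of $\om$ with respect to a background metric. Since $\om$ is asymptotically flat, $S:=3+\sup u$ is finite, and we estimate $S$ in terms of itself.
\begin{enumerate}
\item One has $\Delta_\om\log u\ge -Au$, and $\Delta_\om\log u\ge0$ near infinity. A strictly plurisubharmonic function on the compact part of $M$ absorbs the bad term, and no potential is needed there.
\item Such a function exists. Otherwise $M$ contains a compact set $L$ on which the maximum principle holds. In a compactification of $M$, a rational curve can be moved from infinity up to $L$, and a continuity principle shows that $L$ contains a rational curve (Theorem~\ref{psh}).
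\item Near infinity $J$ is integrable, and $\om-\Om$ has an approximate potential of size $O(\log S)$ (Lemma~\ref{potential}).
\item The function from (2) can be taken to grow like $\log r$. The approximate potential lets us truncate it at radius about $\sqrt{\log S}$. The maximum principle then yields $\log S\le C+C\log\log S$ (Proposition~\ref{trace}).
\item Higher order estimates and the continuity method finish the proof.
\end{enumerate}

\section{Preliminaries}\label{prel}

Let $J_0$ and $\om_0$ be the standard complex and symplectic structures of $\C^2$. All data are smooth. A \emph{rational curve} is the image of a nonconstant pseudoholomorphic sphere. A symplectic four-manifold is \emph{minimal} if it contains no embedded symplectic sphere of square $-1$.

\begin{defi}[ALE data]
A connected symplectic four-manifold $(M,\Om)$ is \emph{ALE} if, outside a compact set, it is identified with the exterior of a ball in $(\C^2/\Gamma,\om_0)$. Here $\Gamma\subset\mathrm U(2)$ is finite and acts freely on $\C^2\setminus\{0\}$. A pair $(J,\sigma)$ is \emph{standard} at the points of the end where it equals $(J_0,\om_0^2)$.
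\end{defi}

After rescaling, we assume that all data are standard on the end $\{|z|\ge1\}/\Gamma$. We put $r=|z|$ there, $r=1$ elsewhere, and $M_R=\{r\le R\}$. Tensors on the end are identified with their lifts to $\C^2$. Let $\Om_+$ be the $J$-invariant part of $\Om$. Norms, derivatives and integrals refer to the metric $\Om_+(\cdot,J\cdot)$.

\begin{defi}[Solutions]
On an ALE manifold, a \emph{solution} of \eqref{CY} is a $J$-compatible symplectic form $\om$ such that $\om^2=\sigma$, the form $\om-\Om$ is exact, and $\nabla^k(\om-\Om)=O(r^{-3-k})$ for all $k\ge0$.
\end{defi}

The domain $M_2$ is a symplectic filling of a spherical space form, so $b^+(M_2)=0$ by a theorem of Lisca \cite{Lis}. Its boundary is a rational homology sphere. Hence $H^2_c(M,\R)\simeq H^2(M,\R)$, and the intersection form is negative definite.

\begin{lem}\label{square}
Let $\eta$ be a closed $2$-form on $M$ with $\nabla^k\eta=O(r^{-\tau-k})$ for all $k$ and some $\tau>2$. Then $\int_M\eta^2\le0$, with equality if $\eta$ is exact.
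\end{lem}

\begin{proof}
Radial integration gives $\eta=d\alpha$ on the end, with $\alpha=O(r^{1-\tau})$. Let $\chi$ be a cutoff supported in the end and equal to $1$ near infinity. Then $\eta_c=\eta-d(\chi\alpha)$ is a compactly supported representative of $[\eta]$. By Stokes' formula $\int\eta^2=\int\eta_c^2$, since the boundary term at radius $R$ is $O(R^{4-2\tau})$.
\end{proof}

\begin{defi}[Levi form]
Set $d^cf=-df\circ J$ and $\cL f(v)=dd^cf(v,Jv)$. A smooth function $f$ is \emph{plurisubharmonic} (psh) if $\cL f\ge0$, and \emph{strictly psh} if $\cL f(v)>0$ for $v\neq0$.
\end{defi}

Every tangent vector $v$ equals $\gamma_s(0)$ for some small $J$-holomorphic disc $\gamma(s+it)$, and then $\cL f(v)=\Delta(f\circ\gamma)(0)$; see \cite{IR}. For a compatible symplectic form $\om$ we write
\[
\tr_\om\eta=\frac{2\,\eta\wedge\om}{\om^2},\qquad \Delta_\om f=\tr_\om dd^cf,\qquad u=\frac{2\,\om\wedge\Om_+}{\Om_+^2}.
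\]
The operator $\Delta_\om$ is the Laplacian of the metric $\om(\cdot,J\cdot)$, and $\Delta_\om f=\cL f(e_1)+\cL f(e_2)$ in a unitary frame for this metric. If $\om^2=\sigma$, the two eigenvalues of $\om$ with respect to $\Om_+$ have sum $u$ and a fixed product. Thus $u$ is bounded below and comparable to $\tr_\om\Om_+$, and an upper bound for $u$ makes $\om$ uniformly equivalent to $\Om_+$.

We need the almost K\"ahler form of the Aubin--Yau inequality.

\begin{prop}[{\cite[\S3]{TWY}}]\label{CL}
If $\om$ is a compatible symplectic form with $\om^2=\sigma$, then
\[
\Delta_\om\log u\ge-Au,
\]
where $A$ depends only on local bounds for $\Om,J,\sigma$. Where the data are standard, $\Delta_\om\log u\ge0$.
\end{prop}

In \cite{TWY} the lower bound has the form $-C(1+\tr_\om\Om_+)$, which is equivalent by the remarks above. The last assertion is the K\"ahler case with flat background.

We also use two facts from regularity theory.
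\begin{enumerate}
\item[(R1)] The equation is elliptic \cite{Don}. Indeed, at each point the compatible forms of square $\sigma$ make up a $3$-manifold, whose tangent space at $\om$ consists of the anti-self-dual forms of $\om(\cdot,J\cdot)$. In coordinates $w$ on this $3$-manifold, $d\om=0$ becomes a system $\sum a^i(x,w)\partial_iw=b(x,w)$ with injective symbol. By Schauder theory, $C^{1,\alpha}$ solutions are smooth, and bounds on $u$ and $|\nabla\om|$ give interior bounds on all derivatives.
\item[(R2)] Let $\om$ be a K\"ahler form of constant determinant on a ball of radius $R$ in $\C^2$, with $c^{-1}\om_0\le\om\le c\,\om_0$. Then $|\nabla^k\om|\le C(c,k)R^{-k}$ on the ball of half the radius \cite{RS}. In particular, such a form on all of $\C^2$ is constant.
\end{enumerate}

\section{Plurisubharmonic functions}

In this section $(X,\Om)$ is a closed connected symplectic four-manifold and $J$ is tamed by $\Om$. We prove the following statement and then apply it to a compactification of $M$.

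\begin{thm}\label{psh}
Let $\Sigma\subset X$ be a simple immersed $J$-holomorphic sphere with $c_1(X)\cdot\Sigma\ge2$. Let $K\subset X\setminus\Sigma$ be a compact set containing no rational curve. Then there is a smooth function on $X$ which is strictly psh near $K$.
\end{thm}

The absence of closed curves would not be enough by itself. McDuff's exact convex domains with disconnected boundary \cite{Mc91} carry no strictly psh defining function. Our use of a moving sphere together with a continuity principle is in the spirit of the work of Ivashkovich and Shevchishin \cite{IS} on envelopes of meromorphy in complex surfaces.

\subsection{Maximum sets}

The next notion is adapted from S\l odkowski \cite{Slo}.

\begin{defi}
A nonempty compact set $L\subset X$ is a \emph{maximum set} if, whenever $f$ is strictly psh near a point $y\in L$, the restriction $f|_L$ does not have a local maximum at $y$.
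\end{defi}

Such sets are produced by the duality of Sullivan \cite{Sul} and Harvey--Lawson \cite{HL}. For the integrable case of the lemma below, see Sibony \cite{Sib}.

\begin{lem}\label{HB}
If no smooth function is strictly psh near the compact set $K$, then $K$ contains a maximum set.
\end{lem}

\begin{proof}
Let $SK$ be the set of unit tangent vectors at points of $K$. The subspace $\{\cL f: f\in C^\infty(X)\}$ of $C^0(SK)$ misses the open cone of positive functions. By the Hahn--Banach theorem, there is a probability measure $\nu$ on $SK$ with $\int\cL f\,d\nu=0$ for all $f$. Let $L\subset K$ be the projection of its support.

Suppose that $f$ is strictly psh near $y\in L$ and that $f|_L$ has a local maximum $f(y)=0$. Subtract a small multiple of the squared distance to $y$. We then have balls $B'\Subset B$ around $y$ and $c>0$ such that $f$ is strictly psh on $B$ and $f<-2c$ on $L\cap(B\setminus B')$. Let $h$ be smooth and convex, zero on $(-\infty,-c]$, with $h'>0$ on $(-c,\infty)$. Multiply $h\circ f$ by a cutoff supported in $B$ and equal to $1$ near $\overline{B'}$. The Levi form of the product is nonnegative over $L$ and positive over $y$. This contradicts the choice of $\nu$.
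\end{proof}

\subsection{A continuity principle}

In $\C^2$, minus the logarithm of the distance to a complex curve is psh. The following lemma is a substitute for this fact. The point is that its constants do not depend on the curve.

Let $U$ be a ball which is relatively compact in a coordinate chart, viewed as a subset of $\R^4$. Choose complex linear isomorphisms $P(y):(\R^4,J(y))\to\C^2$ depending smoothly on $y\in\overline U$, and put
\[
\delta(x,y)=|P(y)(y-x)|.
\]
This function is comparable to the distance on $\overline U$.

\begin{lem}\label{oka}
There are $\kappa,\delta_0>0$, depending only on $U,J,P$, with the following property. Let $L$ be a maximum set, let $f:\bD\to U$ be an immersed $J'$-holomorphic disc and let $\psi$ be a smooth function near $y_0\in L\cap U$. Assume that
\[
(\zeta,y)\longmapsto\psi(y)-\log\delta(f(\zeta),y)
\]
has a local maximum on $\bD\times L$ at $(0,y_0)$. Assume also that $\delta:=\delta(f(0),y_0)$ satisfies $0<\delta<\delta_0$ and $\|J'-J\|_{C^1(U)}\le\delta$. Then there is a unit vector $v$ at $y_0$ such that
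\[
\cL\psi(v)\le\kappa\,(1+|d\psi(y_0)|).
\]
\end{lem}

\begin{proof}
All implied constants depend only on $U,J,P$. Differentiating $\gamma_t=J(\gamma)\gamma_s$, we see that a $J$-holomorphic disc in $U$ satisfies
\begin{equation}\label{lap}
\Delta\gamma=Q_J(\gamma;\gamma_s),\qquad Q_J(y;v):=(\partial_{Jv}J)v-(\partial_vJ)Jv.
\end{equation}
Put $x_0=f(0)$, $w_0=y_0-x_0$ and $Z_0=P(y_0)w_0$, so that $|Z_0|=\delta$. Rescale the parameter of $f$ so that $e=f_s(0)$ is a unit vector.

Since the maximum is critical in $\zeta$, the vector $Z_0$ is real-orthogonal to $P(y_0)e$ and to $P(y_0)J'(x_0)e$. As $J'(x_0)=J(y_0)+O(\delta)$, the Hermitian product of $Z_0/\delta$ with $P(y_0)e$ is $O(\delta)$. So if $\delta_0$ is small, $e$ and $w_0/\delta$ form a uniformly nondegenerate complex basis of $(\R^4,J(y_0))$. Using $J(y_0)$ for scalar multiplication, write
\[
v=\lambda(v)\,e+a(v)\,w_0 .
\]
The forms $\lambda$ and $a$ are complex linear, and $\lambda$ is uniformly bounded.

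Choose a smooth complex valued function $\zeta(y)$ near $y_0$ with
\[
\zeta(y_0)=0,\qquad d\zeta(y_0)=\lambda,\qquad \cL\zeta=0\ \text{ at }y_0 .
\]
For instance, take $\lambda(y-y_0)-\frac14q(y-y_0)$, where $q$ is the Levi form of $\lambda$ at $y_0$. The function
\[
G(y)=\psi(y)-\log\delta\big(f(\zeta(y)),y\big)
\]
has a local maximum on $L$ at $y_0$. Hence $e^G$ is not strictly psh at $y_0$. There are therefore a unit vector $v$ and a $J$-holomorphic disc $\gamma$, with $\gamma(0)=y_0$ and $\gamma_s(0)=v$, such that
\begin{equation}\label{neg}
\Delta(G\circ\gamma)+|\nabla(G\circ\gamma)|^2\le0\quad\text{at }0.
\end{equation}

We compute at the origin. Put $a=a(v)$, $v_1=df_0(\lambda(v))$ and $W=\gamma-f\circ\zeta\circ\gamma$. Note that $v_1=\lambda(v)e+O(\delta)$ is bounded. The function $\zeta\circ\gamma$ has complex linear differential and zero Laplacian at $0$. By \eqref{lap} for $J$ and $J'$,
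\begin{align*}
W_s&=v-v_1=a\,w_0+O(\delta),\\
W_t&=J(y_0)v-J'(x_0)v_1=ia\,w_0+O(\delta),\\
\Delta W&=Q_J(y_0;v)-Q_{J'}(x_0;v_1)=O\big((1+|a|)\delta\big).
\end{align*}
Consequently $Z=P(\gamma)W$ satisfies
\[
Z_s=aZ_0+O(\delta),\qquad Z_t=iaZ_0+O(\delta),\qquad \Delta Z=O\big((1+|a|)\delta\big).
\]
It follows that $|\nabla\log|Z||=|a|+O(1)$. With real inner products we also get
\[
\Delta\log|Z|=\frac{|Z_s|^2+|Z_t|^2+\langle Z,\Delta Z\rangle}{|Z|^2}-2\,\frac{\langle Z,Z_s\rangle^2+\langle Z,Z_t\rangle^2}{|Z|^4}=O(1+|a|),
\]
because the two terms $2|a|^2$ cancel. Since $G\circ\gamma=\psi\circ\gamma-\log|Z|$, inequality \eqref{neg} gives
\[
\cL\psi(v)\le C(1+|a|)-\big(|a|-C-C|d\psi(y_0)|\big)_+^2 .
\]
Maximizing the right-hand side over $|a|$ proves the lemma.
\end{proof}

\begin{prop}\label{contin}
Let $L$ be a maximum set. Let $\Sigma_n$ be closed immersed $J_n$-holomorphic curves converging in the Hausdorff sense to a finite union $\Sigma_\infty$ of rational $J$-curves. Assume that $\ep_n:=\dist(\Sigma_n,L)$ is positive and tends to $0$, and that $\|J_n-J\|_{C^1}\le\ep_n^2$. Then $L$ contains an irreducible component of $\Sigma_\infty$.
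\end{prop}

\begin{proof}
Put $N_n=-\log\ep_n$ and $q_n(y)=-N_n^{-1}\log\dist(y,\Sigma_n)$, so that $\max_Lq_n=1$. Let $Y$ be the set of points $p\in L$ such that, along some subsequence, there are $y_n\in L$ with $y_n\to p$ and $q_n(y_n)\to1$. Then $Y$ is a nonempty compact subset of $L\cap\Sigma_\infty$, and
\begin{equation}\label{offY}
\limsup_n\,\max_Fq_n<1\quad\text{for every compact }F\subset L\setminus Y.
\end{equation}

\begin{claim}\label{nopeak}
Let $U$ and $\kappa$ be as in Lemma~\ref{oka} and let $p\in Y\cap U$. There is no smooth function $\phi$ such that $\phi|_Y$ has a strict local maximum at $p$ and $\cL\phi(v)>\kappa|d\phi(p)|$ for all unit vectors $v$ at $p$.
\end{claim}

Suppose that $\phi$ exists, with $\phi(p)=0$, and pass to a subsequence associated with $p$. Choose a closed ball $B\subset U$ around $p$ and $c>0$ such that $\phi<0$ on $Y\cap B\setminus\{p\}$ and $\cL\phi(v)\ge\kappa|d\phi|+c$ for unit vectors over $B$. The function $\phi$ is negative near $Y\cap\partial B$. Applying \eqref{offY} to the rest of $L\cap\partial B$, we can fix $t>0$ so small that $t\phi\le\frac12$ on $B$ and
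\begin{equation}\label{bdry}
\limsup_n\,\max_{L\cap\partial B}(q_n+t\phi)<1 .
\end{equation}
Let $(x_n,y_n)$ maximize $tN_n\phi(y)-\log\delta(x,y)$ over $(\Sigma_n\cap\overline U)\times(L\cap B)$. For fixed $y$, the maximum over $x$ is $N_n(q_n+t\phi)(y)+O(1)$. As $p\in Y$, the overall maximum is at least $(1-o(1))N_n$. Hence $\delta(x_n,y_n)\to0$, and by \eqref{bdry} the point $y_n$ is interior to $B$ for large $n$. In particular $x_n\in U$. Moreover $\delta(x_n,y_n)\ge C^{-1}\ep_n\ge\|J_n-J\|_{C^1(U)}$ for large $n$. Lemma~\ref{oka}, applied to $\psi=tN_n\phi$ and a branch of $\Sigma_n$ at $x_n$, gives $tN_nc\le\kappa$. This fails for large $n$, and the claim follows.

\smallskip
Taking $\phi=|y-p|^2$ shows that $Y$ has no isolated point. So $Y$ meets the smooth part $\Sigma_\infty^{\rm reg}$, whose complement in $\Sigma_\infty$ is finite. If $Y\cap\Sigma_\infty^{\rm reg}$ is open in $\Sigma_\infty^{\rm reg}$, it contains a connected component of it, and we are done.

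Otherwise, near a boundary point of this set, choose smooth coordinates $(z,w)\in\R^2\times\R^2$ in which $\Sigma_\infty=\{w=0\}$, and fix $U$ and $\kappa$ in this chart. In $U\cap\{w=0\}$ there is a closed round disc which meets $Y$ in exactly one point $p$, lying on its boundary. Let $z_0$ be its center. Put $b=-\log|z-z_0|$ and
\[
\phi=e^{m(b-b(p))}+m'|w|^2\qquad(m,m'>0).
\]
Then $\phi|_Y$ has a strict local maximum at $p$, and for unit vectors $v$ at $p$,
\[
\cL\phi(v)-\kappa|d\phi(p)|\ge m^2\big(db(v)^2+db(Jv)^2\big)-Cm+2m'|dw(v)|^2 .
\]
The tangent plane $\{dw=0\}$ is $J$-invariant and $db$ is nonzero on it. So the right-hand side is positive on this plane for large $m$. It is then positive for all unit $v$ once $m'$ is large. This contradicts Claim~\ref{nopeak}.
\end{proof}

\subsection{Moving a sphere}

The next lemma is a standard argument, going back to Gromov \cite{Gro} and McDuff \cite{Mc92}.

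\begin{lem}\label{move}
Let $\Sigma$ be as in Theorem~\ref{psh} and let $p\in X$. There are tame structures $J_t$, $t\in[0,1]$, as $C^\infty$-close to $J$ as we wish, and a continuous family of immersed $J_t$-holomorphic spheres $\Sigma_t$ homologous to $\Sigma$, such that $\Sigma_0$ is as close to $\Sigma$ as we wish and $p\in\Sigma_1$.
\end{lem}

\begin{proof}
Put $m=c_1\cdot\Sigma-1\ge1$. Choose a smooth path of $m$-tuples of distinct points $p_i(t)$, with $p_i(0)\in\Sigma$ and $p_1(1)=p$.

An immersed sphere in the class $[\Sigma]$ has a normal bundle of degree $m-1$. On sections vanishing at $m$ given points, its normal Cauchy--Riemann operator has index $0$. It is injective, because zeros of solutions count positively, hence invertible \cite{HLS}. So an immersed sphere through $m$ marked points persists, in a locally unique way, under small changes of the points and of the almost complex structure.

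Take a generic path $J_t$ close to the constant path $J$. By the usual dimension counts \cite[Chapter~3]{MS}, \cite[\S4.6]{Wen}, a simple $J_t$-sphere of class $\beta$ through $k\ge0$ of the points $p_i(t)$ satisfies $k\le c_1(\beta)-1$, and it is immersed if equality holds. Consider a stable genus zero $J_t$-curve of class $[\Sigma]$ through all $m$ points. Let $\beta_1,\dots,\beta_l$ be the classes of its distinct underlying simple spheres and $n_j\ge1$ their total multiplicities. Then
\[
m\le\sum_j\big(c_1(\beta_j)-1\big)\le\sum_jn_jc_1(\beta_j)-l=m+1-l .
\]
Hence $l=n_1=1$ and the curve is immersed. By Gromov compactness, the space of pairs formed by $t$ and a marked $J_t$-sphere of class $[\Sigma]$ through the $p_i(t)$ is a finite covering of $[0,1]$. We follow the sheet which starts at the deformation of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{psh}]
If the conclusion fails, Lemma~\ref{HB} gives a maximum set $L\subset K$. For large $n$, apply Lemma~\ref{move} with $p\in L$, arranging that $\|J_t-J\|_{C^n}\le n^{-2}$ and $\dist(\Sigma_0,L)>1/n$. By continuity, some sphere of the family lies at distance exactly $1/n$ from $L$. By Gromov compactness, a subsequence of these spheres converges to a finite union of rational $J$-curves. Proposition~\ref{contin} then gives a rational curve in $L$, contrary to the hypothesis.
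\end{proof}

\subsection{The ALE case}

\begin{cor}\label{rho}
Let $(M,\Om,J)$ be as in Theorem~\ref{thmA}. There is a smooth psh function $\rho$ on $M$ which is strictly psh on $M_1$ and equals $\log r$ for $r\ge3$.
\end{cor}

\begin{proof}
The group $\Gamma$ acts on $\CP^2=\C^2\cup\ell_\infty$. Let $X_0$ be a projective surface obtained from $\CP^2/\Gamma$ by resolving the singular points other than the image $o$ of the origin. A Fubini--Study form on $X_0$ has a local potential $\phi\ge0$ near $o$ which vanishes only at $o$. Replace $\phi$ by a regularized maximum of $\phi$ and $\ep(1+|z|^2)$, with $\ep$ small. This gives a K\"ahler form on $X_0\setminus\{o\}$ which is a multiple of $\om_0$ on a small ball around $o$. After a dilation and a rescaling of the form, we can replace this ball by $M_4$. We obtain a closed symplectic manifold $X\supset M_4$ with a tame almost complex structure extending $J$.

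Let $\ell\subset\CP^2$ be a general line missing the ball, and let $\Sigma\subset X\setminus M_4$ be its image. The map $\ell\to\Sigma$ is generically injective, and it is an immersion on $\ell\cap\C^2$. Let $k$ be the number of scalar matrices in $\Gamma$. Near $\ell\cap\ell_\infty$, in the coordinates $s=z_2/z_1$ and $t=1/z_1$, the quotient map is $(s,t)\mapsto(s,t^k)$. There $\ell=\{s=s_0+ct\}$, with $c\ne0$ because $0\notin\ell$. So $\Sigma$ is immersed. The ramification formula gives $c_1(X)\cdot\Sigma=3+(k-1)\ge3$.

By Theorem~\ref{psh}, there is a strictly psh function $\rho_0$ near $M_3$. Let $h$ be smooth and convex, constant on $(-\infty,0]$, with $h''>0$ on $(0,\log3)$ and $h(t)=t$ for $t\ge\log3$. Then $h(\log r)$ is psh on $M$ and strictly psh on $\{1<r<3\}$. Let $\beta$ be a cutoff supported in $M_2$ and equal to $1$ on $M_{3/2}$. For small $\ep'>0$, the function $\rho=h(\log r)+\ep'\beta\rho_0$ has the required properties.
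\end{proof}

\begin{rem}\label{unif}
The same $\rho$ works for every structure which is $C^1$-close to $J$ and standard on the end. So finitely many such functions suffice for a compact family of structures without rational curves.
\end{rem}

\section{A priori estimates}

Let $(J,\sigma)$ belong to a compact family of data as in Theorem~\ref{thmA}, and let $\om$ be a solution. We write
\[
\theta=\om-\Om,\qquad S=3+\sup_Mu<\infty .
\]
Constants depend only on $(M,\Om)$ and on the family.

\begin{lem}\label{L1}
On the end we have $u\ge2$ and $(u-2)\,\om_0^2=-\theta^2$. Moreover
\[
\int_{M_1}u+\int_{M\setminus M_1}(u-2)\le C .
\]
\end{lem}

\begin{proof}
Since $\om$ is $J$-invariant, $2\,\om\wedge\Om=u\,\Om_+^2$. Hence $-\theta^2=u\,\Om_+^2-\sigma-\Om^2$. On the end this equals $(u-2)\om_0^2$, and $u\ge2$ there because the eigenvalues of $\om$ have product $1$. The estimate follows from the identity $\int_M\theta^2=0$ of Lemma~\ref{square}.
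\end{proof}

The $dd^c$-lemma fails on the exterior of a ball in $\C^2$. However, the error is controlled by Lemma~\ref{L1} alone. Let $\chi$ be a radial cutoff which vanishes for $r\le2$ and equals $1$ for $r\ge3$. Let $\cN$ be convolution with the fundamental solution $-(4\pi^2|z|^2)^{-1}$ of the Euclidean Laplacian $\Delta_0$, and put
\[
\varphi=\cN\big(\chi\,(u-2)\big).
\]
This function is $\Gamma$-invariant and nonpositive, and it tends to $0$ at infinity.

\begin{lem}\label{potential}
On $\{r\ge4\}$ we have $\theta=dd^c\varphi+E$, with
\[
|\nabla^kE|\le C_k\,r^{-3-k}\qquad\text{and}\qquad|\varphi|\le C\log S .
\]
\end{lem}

\begin{proof}
Apply $\cN$ to the coefficients of $\chi\theta$. We get a $(1,1)$-form $\xi=\frac i2\sum\xi_{j\bar k}\,dz_j\wedge d\bar z_k$ on $\C^2$ with $\Delta_0\xi=\chi\theta$ and $\sum\xi_{l\bar l}=\varphi$. The identity
\[
\partial_l\partial_{\bar l}\xi_{j\bar k}-\partial_j\partial_{\bar k}\xi_{l\bar l}
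=\partial_{\bar l}\big(\partial_l\xi_{j\bar k}-\partial_j\xi_{l\bar k}\big)+\partial_j\big(\partial_{\bar l}\xi_{l\bar k}-\partial_{\bar k}\xi_{l\bar l}\big)
\]
shows that the coefficients of $E:=\chi\theta-dd^c\varphi$ are constant linear combinations of first derivatives of $d\xi=\cN(d\chi\wedge\theta)$. The form $d\chi\wedge\theta$ is supported in $\{2\le r\le3\}$, and it is bounded in $L^1$ by Lemma~\ref{L1}. This gives the bounds on $E$.

Now let $|z|\ge4$. By Lemma~\ref{L1}, the complement of $B(z,1)$ contributes at most $C$ to $|\varphi(z)|$. Since $\om$ is closed and positive, Lelong's monotonicity formula gives
\[
s^{-2}\int_{B(z,s)}u\le\int_{B(z,1)}u\le C\qquad(0<s\le1).
\]
The left-hand side is also at most $CSs^2$. Summing over dyadic shells, we get
\[
\int_{B(z,1)}\frac{u(y)}{|z-y|^2}\,dy\le C\sum_{j\ge0}\min(1,4^{-j}S)\le C\log S. \qedhere
\]
\end{proof}

We come to the main estimate.

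\begin{prop}\label{trace}
We have $S\le C$.
\end{prop}

\begin{proof}
\emph{Step 1: the compact part.} Let $\rho$ be given by Corollary~\ref{rho} and Remark~\ref{unif}. Then $\Delta_\om\rho\ge0$ on $M$ and $\Delta_\om\rho\ge C^{-1}u$ on $M_1$. By Proposition~\ref{CL}, there is a uniform constant $B\ge1$ such that $\log u+B\rho$ is subharmonic on $M$. Put $m(R)=\max_{r=R}\log u$. The maximum principle gives
\begin{equation}\label{inner}
\log u+B\rho\le m(R)+B\log R\quad\text{on }M_R,\qquad R\ge3 .
\end{equation}
In particular, $m(R)+B\log R$ is nondecreasing for $R\ge3$.

\smallskip
\emph{Step 2: a barrier on the end.} By Lemma~\ref{potential}, there is a uniform $R_0\ge4$ such that $-\frac14\om_0\le E\le\frac14\om_0$ for $r\ge R_0$. In this region $\tr_\om\om_0=u$, so
\begin{equation}\label{phi}
\Delta_\om(-\varphi)=u-2+\tr_\om E\ge\frac u4\qquad\text{wherever }u\ge4 .
\end{equation}
Fix a smooth nondecreasing function $\eta$ on $(0,\infty)$ with $\eta(s)=\log s$ for $s\le1$ and $\eta(s)=1$ for $s\ge3$. Put
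\[
\ell_R=\log R+\eta(r/R).
\]
This function equals $\log r$ for $r\le R$, is at most $1+\log R$, and satisfies $dd^c\ell_R\ge-C_1R^{-2}\om_0$ for a fixed constant $C_1$. Set
\[
\Lambda=1+\sup_{r\ge R_0}|\varphi|,\qquad R_1=e^2R_0,\qquad R=\max\big(R_1,\,4\sqrt{BC_1\Lambda}\,\big),
\]
and consider on $\{r\ge R_0\}$ the function
\[
H=\log u+2B\,\ell_R-\frac{\varphi}{\Lambda}.
\]
Note that $0\le-\varphi/\Lambda\le1$. By Proposition~\ref{CL} and \eqref{phi}, wherever $u\ge4$ we have
\begin{equation}\label{strict}
\Delta_\om H\ge\Big(\frac1{4\Lambda}-\frac{2BC_1}{R^2}\Big)u\ge\frac{u}{8\Lambda}>0 .
\end{equation}

\smallskip
\emph{Step 3: conclusion.} The supremum of $H$ is not attained on $\{r=R_0\}$. Indeed, the monotonicity from Step 1 gives
\[
\max_{r=R_1}H\ge m(R_1)+2B\log R_1\ge m(R_0)+2B\log R_0+2B>\max_{r=R_0}H .
\]
So the supremum is either approached at infinity, where $u\to2$, or attained at an interior point, where $u<4$ by \eqref{strict}. In both cases
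\[
\sup H\le\log4+2B(1+\log R)+1 .
\]
Since $\log u\le H$, we get $\log u\le C+2B\log R$ on $\{r\ge R_0\}$. By \eqref{inner} at radius $R_0$, the same bound holds on $M_{R_0}$ with a larger $C$. Finally $R^2\le C\Lambda\le C\log S$ by Lemma~\ref{potential}. Therefore
\[
\log S\le C+B\log\log S,
\]
and $S$ is bounded.
\end{proof}

\begin{prop}\label{higher}
The estimates \eqref{bounds} hold.
\end{prop}

\begin{proof}
By Proposition~\ref{trace}, $\om$ is uniformly equivalent to $\Om_+$. Suppose that $L_j=\sup|\nabla\om_j|\to\infty$ for a sequence of solutions. Choose coordinates centered at points where the supremum is attained, and replace the coefficients $\om_j(x)$ by $\om_j(x/L_j)$. The new forms are closed, uniformly positive, bounded and uniformly Lipschitz. They solve the equation for data converging smoothly to constant ones. By (R1), a subsequence converges in $C^1_{\rm loc}$ to a K\"ahler form of constant determinant on $\C^2$. The limit is uniformly equivalent to $\om_0$ and has nonzero gradient at the origin, which contradicts (R2). Hence $|\nabla\om|$ is uniformly bounded, and by (R1) so are all higher derivatives.

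It remains to prove the decay. On $\{r\ge4\}$, (R2) gives $|\nabla^k\om|\le C_kr^{-k}$. There $\theta$ is a closed $(1,1)$-form with $\theta\wedge(\om+\om_0)=0$. So it is anti-self-dual, hence harmonic, for the K\"ahler metric $\om+\om_0$. Interior estimates for this linear equation give
\begin{equation}\label{harm}
|\nabla^k\theta(z)|\le C_k|z|^{-2-k}\,\|\theta\|_{L^2(B(z,|z|/2))}\qquad(|z|\ge8).
\end{equation}
If $\lambda^{\pm1}$ are the eigenvalues of $\om$, then $(\lambda-1)^2=\lambda(u-2)$. Thus $|\theta|^2\le C(u-2)$, and $\theta$ is bounded in $L^2$ by Lemma~\ref{L1}. It follows that $|\nabla^k\theta|\le C_kr^{-2-k}$. Since $u-2$ is quadratic in $\theta$, we get $|\nabla^k(u-2)|\le C_kr^{-4-k}$.

To estimate $\varphi$ near $z$, split the source $\chi(u-2)$ with a cutoff adapted to $B(z,|z|/2)$. Use the pointwise bounds for the near part and the $L^1$ bound for the far part. This gives $|\nabla^k\varphi|\le C_kr^{-2-k}$. The decay in \eqref{bounds} now follows from $\theta=dd^c\varphi+E$ and Lemma~\ref{potential}.
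\end{proof}

\section{Applications}

\subsection{Existence and uniqueness on ALE manifolds}

We run the continuity method along a path of structures without rational curves.

\begin{lem}\label{path}
Let $J$ be as in Theorem~\ref{thmA}. There is a smooth path $(J^t)_{t\in[0,1]}$ of tame structures, standard on the end and without rational curves, such that $J^0$ is compatible with $\Om$ and $J^1=J$.
\end{lem}

\begin{proof}
If a structure is standard on the end, the maximum principle shows that each of its closed curves lies in $M_1$ and meets the interior of $M_1$. So Gromov compactness applies, and perturbations supported in $M_1$ achieve transversality for simple curves.

Take a generic compatible $J^0$ and a generic tame path from $J^0$ to $J$. For $t<1$, a simple $J^t$-sphere of class $\beta$ has $c_1(\beta)\ge1$. It also has $\beta^2<0$, since $\Om(\beta)>0$ and the intersection form is negative definite. By the adjunction formula it is embedded, with $c_1(\beta)=1$ and $\beta^2=-1$.

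Fix such a class, and consider the set of $t\in[0,1)$ for which it is represented by a simple $J^t$-sphere. This set is open by automatic transversality \cite{HLS}. It is closed in $[0,1)$, because every nonconstant component of a Gromov limit has $c_1\ge1$. If it were nonempty, letting $t\to1$ would produce a rational $J$-curve. So it is empty.
\end{proof}

Let $C^{k,\alpha}_{-\tau}$ denote the weighted H\"older space of tensors decaying like $r^{-\tau}$.

\begin{lem}\label{surj}
For the metric defined by a solution $\om$, the operator $d^+:C^{2,\alpha}_{-2}(\Lambda^1)\to C^{1,\alpha}_{-3}(\Lambda^+)$ is surjective.
\end{lem}

\begin{proof}
We use the standard theory of elliptic operators on conical ends \cite{LM}. The Hodge Laplacian on $\Lambda^+$ is $2d^+d^*$, and it has no indicial roots in $(-2,0)$. So it is Fredholm of index zero from $C^{3,\alpha}_{-1}$ to $C^{1,\alpha}_{-3}$, and an element $\eta$ of its kernel is $O(r^{-2+\ep})$ for all $\ep>0$. Integration by parts shows that $\eta$ is closed and coclosed. As $d+d^*$ has no indicial roots in $(-3,0)$, we get $\eta=O(r^{-3+\ep})$, with the corresponding bounds on derivatives. By Lemma~\ref{square}, $\int|\eta|^2=\int\eta^2\le0$. Hence $d^+d^*$ is invertible.
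\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $\om$ and $\om'$ are two solutions, then $\eta=\om-\om'$ is $J$-invariant and $\eta\wedge(\om+\om')=0$. So $\eta$ is anti-self-dual for the metric defined by $\om+\om'$. It is also exact, so $\int\eta^2=0$ by Lemma~\ref{square}, and $\eta=0$. This is Donaldson's uniqueness argument \cite{Don}.

For existence, take $J^t$ from Lemma~\ref{path} and put $\sigma_t=(1-t)\Om^2+t\sigma$. Let $I$ be the set of $t\in[0,1]$ for which $(J^t,\sigma_t)$ admits a solution. It contains $0$, with solution $\Om$. It is closed by Proposition~\ref{higher}, since a $C^\infty_{\rm loc}$ limit of exact forms is exact.

Let $t_0\in I$, with solution $\om$. Let $\Pi_t$ be the projection onto $J^t$-anti-invariant $2$-forms. For $t$ near $t_0$, identify its image with that of $\Pi_{t_0}$ by projection, and consider
\[
(t,b)\longmapsto\big(\Pi_t(\om+db),\ (\om+db)^2-\sigma_t\big)\in C^{1,\alpha}_{-3},\qquad b\in C^{2,\alpha}_{-2}(\Lambda^1).
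\]
The self-dual forms of $\om(\cdot,J^{t_0}\cdot)$ are spanned by $\om$ and the anti-invariant forms. So the derivative in $b$ at $(t_0,0)$ is $d^+$, up to a bundle isomorphism. By Lemma~\ref{surj} and the implicit function theorem, the map has a small zero $b$ for every $t$ near $t_0$. Then $\om+db$ is compatible with $J^t$ and has square $\sigma_t$. It is smooth by (R1), and its derivatives have the required decay by (R2) and \eqref{harm}. Thus $I$ is open, and $1\in I$. The uniform bounds are given by Proposition~\ref{higher}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
If $\Om$ is exact, a tame structure has no closed curves, by Stokes' formula.

Suppose that $M$ is minimal, and consider the tame structures which are standard on a fixed end. As in Lemma~\ref{path}, a simple sphere for a generic one would be embedded with square $-1$. So a generic structure has no rational curves. The absence of rational curves is also an open condition: closed curves lie in $M_1$, and by Remark~\ref{unif} all nearby structures admit a strictly psh function there.
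\end{proof}

\subsection{Localization on closed manifolds}

Any two closed $J$-curves in $\CP^2$ intersect, so Theorem~\ref{thmC} is a special case of the following statement.

\begin{thm}
Let $(X,\Om,J)$ and $\Sigma$ be as in Theorem~\ref{psh}. Let $V$ be an open set which contains $\Sigma$ and meets every rational curve. There is a constant $C$, depending only on $\Om,J,\sigma,V$, such that every compatible symplectic form with $\om^2=\sigma$ satisfies
\[
\sup_Xu\le C\sup_Vu .
\]
Moreover, each $C^k$ norm of $\om$ is bounded in terms of $k$, these data and $\sup_Vu$.
\end{thm}

\begin{proof}
By Theorem~\ref{psh}, there is $\rho\in C^\infty(X)$ which is strictly psh near $X\setminus V$. By Proposition~\ref{CL}, $\Delta_\om(\log u+B\rho)>0$ on $X\setminus V$ for some $B$ independent of $\om$. So the maximum of $\log u+B\rho$ is attained in $V$, which gives the first assertion. The second follows from the first paragraph of the proof of Proposition~\ref{higher}.
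\end{proof}

\begin{thebibliography}{FLSV13}

\bibitem[BFV15]{BFV} E.~Buzano, A.~Fino and L.~Vezzoni, \emph{The Calabi--Yau equation on the Kodaira--Thurston manifold, viewed as an $S^1$-bundle over a $3$-torus}, J. Differential Geom. \textbf{101} (2015).

\bibitem[Don06]{Don} S.~K. Donaldson, \emph{Two-forms on four-manifolds and elliptic equations}, in: Inspired by S.~S. Chern, Nankai Tracts Math. \textbf{11}, World Scientific, 2006.

\bibitem[FLSV13]{FLSV} A.~Fino, Y.~Y. Li, S.~Salamon and L.~Vezzoni, \emph{The Calabi--Yau equation on $4$-manifolds over $2$-tori}, Trans. Amer. Math. Soc. \textbf{365} (2013).

\bibitem[Gro85]{Gro} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

\bibitem[GP24]{GP} B.~Guo and D.~H. Phong, \emph{On $L^\infty$ estimates for fully non-linear partial differential equations}, Ann. of Math. \textbf{200} (2024).

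\bibitem[HL83]{HL} R.~Harvey and H.~B. Lawson, \emph{An intrinsic characterization of K\"ahler manifolds}, Invent. Math. \textbf{74} (1983).

\bibitem[HLS97]{HLS} H.~Hofer, V.~Lizan and J.-C. Sikorav, \emph{On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. \textbf{7} (1997).

\bibitem[IR04]{IR} S.~Ivashkovich and J.-P. Rosay, \emph{Schwarz-type lemmas for solutions of $\bar\partial$-inequalities and complete hyperbolicity of almost complex manifolds}, Ann. Inst. Fourier \textbf{54} (2004).

\bibitem[IS99]{IS} S.~Ivashkovich and V.~Shevchishin, \emph{Structure of the moduli space in a neighborhood of a cusp-curve and meromorphic hulls}, Invent. Math. \textbf{136} (1999).

\bibitem[Joy00]{Joyce} D.~Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem[Lis98]{Lis} P.~Lisca, \emph{Symplectic fillings and positive scalar curvature}, Geom. Topol. \textbf{2} (1998).

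\bibitem[LM85]{LM} R.~Lockhart and R.~McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{12} (1985).

\bibitem[McD91]{Mc91} D.~McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. \textbf{103} (1991).

\bibitem[McD92]{Mc92} D.~McDuff, \emph{Immersed spheres in symplectic $4$-manifolds}, Ann. Inst. Fourier \textbf{42} (1992).

\bibitem[MS12]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[RS84]{RS} D.~Riebesehl and F.~Schulz, \emph{A priori estimates and a Liouville theorem for complex Monge--Amp\`ere equations}, Math. Z. \textbf{186} (1984).

\bibitem[Sib18]{Sib} N.~Sibony, \emph{Levi problem in complex manifolds}, Math. Ann. \textbf{371} (2018).

\bibitem[Slo86]{Slo} Z.~S\l odkowski, \emph{Local maximum property and $q$-plurisubharmonic functions in uniform algebras}, J. Math. Anal. Appl. \textbf{115} (1986).

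\bibitem[Sul76]{Sul} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976).

\bibitem[TW11]{TW} V.~Tosatti and B.~Weinkove, \emph{The Calabi--Yau equation on the Kodaira--Thurston manifold}, J. Inst. Math. Jussieu \textbf{10} (2011).

\bibitem[TWY08]{TWY} V.~Tosatti, B.~Weinkove and S.-T. Yau, \emph{Taming symplectic forms and the Calabi--Yau equation}, Proc. London Math. Soc. \textbf{97} (2008).

\bibitem[Wei07]{Wei} B.~Weinkove, \emph{The Calabi--Yau equation on almost-K\"ahler four-manifolds}, J. Differential Geom. \textbf{76} (2007).

\bibitem[Wen10]{Wen} C.~Wendl, \emph{Lectures on holomorphic curves in symplectic and contact geometry}, arXiv:1011.1690.

\bibitem[Yau78]{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978).

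\end{thebibliography}

\end{document}
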